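# Smooth Schoen–Yau descent in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a singular minimizing hypersurface or μ-bubble in positive scalar curvature can be changed, in an arbitrarily small neighbourhood of its singular set, into a closed smooth hypersurface that admits positive scalar curvature. This proves Rosenberg's $S^1$-stability conjecture, the Rosenberg–Stolz conjectures for $X\times\mathbb R$ and $X\times\mathbb R^2$, and Gromov's band width conjecture, for all closed manifolds $X$ of dimension at least five. The main tool is a small scale-invariant perturbation of area which retains a monotonicity formula and makes every singular cone unstable.

## 1. Introduction

Write *psc* for positive scalar curvature. Zadeh [Z] used the Roe–Higson partitioned index theorem to show that an area-enlargeable hypersurface obstructs complete uniformly psc metrics on a spin manifold that retracts to it. The general question is whether the mere absence of a psc metric on the hypersurface is an obstruction. We prove the following.

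**Theorem A.** *Let $(M,g)$ have dimension $n+1\ge4$.*

1. *If $M$ is closed, oriented and psc, then every class in $H_n(M;\mathbb Z)$ is represented by a closed embedded hypersurface that admits psc.*
2. *Let $M$ be compact, with $\partial M=\partial_-\sqcup\partial_+$ and both parts nonempty. Let $h$ be smooth in the interior, with $h\to\pm\infty$ at $\partial_\mp$ and*
$$\operatorname{Sc}_g+\tfrac{n+1}{n}h^2-2|\nabla h|>0.\tag{1.1}$$
*Then $\partial_-$ is separated from $\partial_+$ by a closed embedded hypersurface that admits psc.*
3. *If $M$ is complete and psc, then every closed hypersurface that partitions $M$ into two noncompact pieces is bordant in $M$ to a closed embedded hypersurface that admits psc.*

**Theorem B.** *Let $X$ be a closed connected manifold of dimension $n\ge5$ with no psc metric. Then:*

1. *$X\times S^1$ has no psc metric.*
2. *$X\times\mathbb R$ has no complete psc metric.*
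3. *$X\times\mathbb R^2$ has no complete uniformly psc metric.*
4. *If a metric on $X\times[-1,1]$ has $\operatorname{Sc}\ge n(n+1)$, then the two boundary components are at distance at most $2\pi/(n+1)$.*

These statements were conjectured by Rosenberg [Ro, Conjecture 1.24], Rosenberg and Stolz [RS, §7], and Gromov [G1, Conjecture C]. They are false for $n=4$; see [CRZ, Le]. We assume neither a spin structure nor orientability.

**Previous results.** Theorem A(1) is due to Schoen and Yau [SY1] in ambient dimension at most 7. Generic regularity extends it to dimension 8 (Smale [Sm]), to dimensions 9 and 10 (Chodosh–Mantoulidis–Schulze [CMS]), and to dimension 11 (Chodosh–Mantoulidis–Schulze–Wang [CMSW]). For orientable manifolds of ambient dimension at most 7, Theorem B was proved with Gromov's μ-bubbles [G2] by Räde [Rä] and Cecchini–Räde–Zeidler [CRZ].

In arbitrary dimension, the conclusions of Theorem B were known when $X$ carries a specific obstruction, such as a nonzero Rosenberg index [HPS, Ce, Ze]. Recent work also proves many particular obstructions in high dimensions without spin assumptions [SY2, Lo, BHHSZ, BW, BZ, O]. Theorem B needs more than such an obstruction: it needs a closed smooth psc hypersurface on which to do surgery. Xu's preprint [X] announces B(1) for oriented $X$ with $\chi(X)=0$; we do not use it.

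Smoothings of minimizing *cones* are due to Hardt–Simon [HS] and Z. Wang [W]. We smooth arbitrary minimizing hypersurfaces within the class of almost minimizers (Theorem 9). We do not prove generic regularity of exact minimizers.

**The idea.** Use the time $t=-\log r$ around a singular point. Area then resembles
$$\int e^{-nt}\bigl(\tfrac12|\dot w|^2+\mathcal V(w)\bigr)dt,$$
where $\mathcal V$ is the area of the link. The monotonicity formula drives $w$ towards critical points of $\mathcal V$.

At a singular cone, $\mathcal V$ is strictly concave in some direction other than the translations. Let $\ell$ be its derivative in such directions. Replace $\mathcal V$ by $\mathcal V-\delta^2\Psi(\ell/\delta)$, where $\Psi$ is bounded and has a large Hessian at $0$. Concavity prevents new critical points, and the old ones become too unstable to be minimizing. Since only the potential has changed, monotonicity survives.

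This must be done for all centres at once. We therefore evaluate $\ell$ on thin neighbourhoods of the spheres normal to an approximate spine. The distance to any possible centre is almost constant there. There is one term for each spine dimension, and the terms have widely separated amplitudes.

Minimizers are smooth for $n\le6$, so in §§2–8 we assume $n\ge7$. Put $N=n+1$.

## 2. Almost minimizers

For a set $E$ of finite perimeter, let $P$, $\mu=\mu_E$ and $\nu$ denote the perimeter, the perimeter measure and the outer normal. On the smooth part of $\Sigma=\partial E$, put $\mathrm{II}=\nabla\nu$ and $H=\operatorname{tr}\mathrm{II}$. For standard compactness and regularity theory see [M].

Call $E$ *$\varepsilon$-minimizing below scale $r_*$* if
$$P(E;B_t)\le P(F;B_t)+\varepsilon t^n\qquad\text{whenever }E\triangle F\Subset B_t,\ t\le r_*.$$
Let $\mathfrak M$ be the space of entire perimeter minimizers in $\mathbb R^N$, including $\emptyset$ and $\mathbb R^N$. It is compact in $L^1_{\rm loc}$. We always take $r_*$ small compared with the ambient geometry. As $\varepsilon\to0$, the blow-ups $(E-x)/t$ with $t\le\varepsilon r_*$ approach $\mathfrak M$ uniformly, with convergence of perimeter measures. On a manifold, blow-ups are taken in normal coordinates.

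For a member of $\mathfrak M$, let $\varrho(x)$ be the supremum of those $t$ for which its boundary is smooth in $B_t(x)$ with $|\mathrm{II}|\le1/t$. This is 1-Lipschitz in $x$ and continuous on $\mathfrak M$.

Finitely many moments $\int_E\varphi_k$, with $\varphi_k\in C_c^\infty$, separate the compact sets $\{\varrho(0)\le1\}$ and $\{\varrho(0)\ge2\}$. Take a smooth function of these moments and average it over $O(N)$. We obtain a function $f(E)\in[0,1]$, defined for all measurable sets, which is $0$ near the first compact set and $1$ near the second.

Put $f(x,t)=f((E-x)/t)$. All its derivatives obey scale-invariant bounds independent of $E$. Define
$$\rho(x)=\sup\bigl(\{t\le\varepsilon r_*:f(x,t)>0\}\cup\{0\}\bigr).$$
Call $E$ *regular at $x$* if $\rho(x)>0$.

**Lemma 1.** *For $\varepsilon\le\varepsilon(n)$ the following hold.*

1. *If $f(x,t)>0$, then $f(x,t')=1$ for all $t'\le t/2$.*
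2. *We have $\rho(x)\le C(\rho(y)+|x-y|)$.*
3. *For $s\le R\ll\varepsilon r_*$, the set $\{\rho\le s\}\cap B_R$ is covered by $C(R/s)^{n-3}$ balls of radius $s$.*

*Proof.* If $f(x,t)>0$, then a minimizer close to the blow-up has $\varrho(0)>1$. This proves (1) for $t'\in[t/8,t/2]$, and we iterate. The same comparison gives (2). It also shows that $\rho$ and $\varrho$ are comparable on any fixed range of scales.

By Cheeger–Naber [CN], for members of $\mathfrak M$ the set $\{\varrho\le4\lambda\}\cap B_1$ is covered by $C\lambda^{-(n-6)}$ balls of radius $\lambda$. Fix $\lambda$ so small that this number is at most $\lambda^{-(n-3)}$. Transfer the bound to $\rho$ by compactness, and iterate. ∎

By (1), regularity on a compact set persists under small $L^1$ perturbations among such almost minimizers.

Fix a smooth nondecreasing function $\sigma_1$ with $\sigma_1=0$ on $[0,\frac12]$ and $\sigma_1=1$ near $1$. For a $j$-plane $V$, let $\mathcal P(V)$ be the space of tangent vector fields on the unit sphere of $V^\perp$ whose components are polynomials of degree at most $D$. We identify it with its dual by the $L^2$ product.

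A *$V$-cone* is a singular member of $\mathfrak M$ that is invariant under dilation about every point of $V$. Its *link* is its boundary in the unit sphere of $V^\perp$. Let $Q(a)$ be the second variation of the area of the link with normal speed $\sigma_1(f(x,c_0))\langle a,\nu\rangle$.

**Lemma 2.** *There are dimensional constants $c_0,c_1>0$ and $D$ such that, for every $V$-cone with $\dim V=j$, the form $Q$ on $\mathcal P(V)$ has at least $N-j$ eigenvalues below $-3c_1$.*

*Proof.* The index form of the link is
$$Q_0(u)-(n-j-1)\int u^2,\qquad Q_0(u)=\int|\nabla u|^2-|\mathrm{II}|^2u^2.$$
Stability gives $|\mathrm{II}|\in L^2$, and the singular set has zero capacity. So bounded functions with gradient in $L^2$ can be approximated, for this form, by functions supported in the regular part.

Suppose that the full spine has dimension $k\ge j$. The functions $\langle e,\nu\rangle$ span a space of dimension $N-k$ in the kernel of $Q_0$, and $Q_0(1)<0$. This gives $N-k+1$ negative directions.

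The $k-j$ linear coordinates along the rest of the spine satisfy $\Delta y=-(n-j-1)y$. On their span the index form is $-\int|\mathrm{II}|^2y^2<0$. They are odd under reflection of the spine, whereas the previous functions are even. In total we have $N-j$ negative directions.

Cut these off near the singular set. By compactness of the family of $V$-cones, this can be done uniformly, with supports where $f(x,c_0)=1$. Extend the resulting normal fields to the sphere and approximate them by polynomial fields. ∎

## 3. A modified area functional

Sections 3–6 prove the following local result.

**Proposition 3.** *Let $M^N$ be closed and $h\in C^\infty(M)$. Let $K$ be a compact subset of an open set $\Omega\subset M$ that is isometric to a finite disjoint union of smooth Euclidean domains. For every sufficiently small $\varepsilon>0$ there is a set $E$, regular at every point of $K$, such that*
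$$P(E;B_t)+\int_{E\cap B_t}h\le P(F;B_t)+\int_{F\cap B_t}h+\varepsilon t^n\qquad\text{whenever }E\triangle F\Subset B_t.\tag{3.1}$$

The set $E$ will minimize $P+\int_Eh+\mathcal R$. We describe $\mathcal R$ for one component of $\Omega$, regarding $E\cap\Omega$ as a subset of $\mathbb R^N$. For several components, add the functionals.

### Parameters

After the constants of Lemma 2, we choose, in this order, $\Lambda$ large, $\omega$ small, $\kappa$ small and $\delta$ small.

Let $\Psi(y)=\psi(|y|)$, where $\psi$ is smooth, is constant for large arguments, and satisfies
$$\psi(t)=\tfrac\Lambda2t^2\ \text{ on }[0,\tfrac1{2\Lambda}],\qquad \psi'\ge\tfrac12\ \text{ on }[\tfrac1{2\Lambda},\tfrac1\omega],\qquad0\le\psi'\le1,\qquad-\omega\le\psi''\le\Lambda.$$
Thus $-\omega\le D^2\Psi\le2\Lambda$.

Fix a large dimensional constant $q$. For the *levels* $j=0,\dots,n-7$ define
$$\delta_{-1}=\delta,\quad\delta_0=\frac\delta\kappa,\quad\kappa_j=\frac\delta{\delta_j},\quad\tau_j=\kappa_j^2,\quad\delta_j'=\frac{\delta_j}{\kappa_j},\quad\delta_j''=\frac{\delta_j}{\kappa_j^q},\quad\delta_{j+1}=\frac{\delta_j''}\kappa.$$
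All ratios of these amplitudes are powers of $\kappa$.

Next choose $r_0$ so small that $r_0/\delta^2\ll\operatorname{dist}(K,\partial\Omega)$ and that $h$, rescaled as a curvature to scale $r_0/\delta$, is $O(\delta^2)$ in $C^{100N}$. Put $r_1=r_0\delta^8e^{-1/\delta^2}$. In §§3–6 the upper limit in the definition of $\rho$ is $r_0/\delta$.

Constants in $\lesssim$ and $O(\cdot)$ are independent of $\kappa$ and $\delta$. Constants in $O_\kappa(\cdot)$ may depend on $\kappa$, and $o(1)$ refers to $\delta\to0$. Constants $c,C$ are also independent of $\Lambda$ and $\omega$, while $C_\Lambda$ may depend on $\Lambda$.

### Measuring symmetry

Let $\mathfrak g$ be the space of fields $Z(x)=bx+e$, with $b\in\mathbb R$ and $e\in\mathbb R^N$. Write $Z_p(x)=x-p$ and $\xi_Z=\langle Z,\nu\rangle$. For an affine plane $V$, let $\mathfrak g_V=\operatorname{span}\{Z_p:p\in V\}$.

Balls $\alpha=(z,s)$ form a hyperbolic upper half-space, with distance $d$ and measure $d\alpha=s^{-N-1}dz\,ds$. Put $|Z|_\alpha^2=b^2+|Z(z)|^2/s^2$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.

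For $j\ge-1$, let $\mathcal H_j$ be the Hilbert space with squared norm
$$\sum_{k\le100N+j}\int\langle x\rangle^{2(100N+j)}|\nabla^k\varphi|^2.$$
For a normal velocity $v$, let $\|v\|_{\alpha,j}$ be the norm in $\mathcal H_j^*$ of the functional
$$\varphi\mapsto s^{-N}\int\varphi\Bigl(\frac{x-z}s\Bigr)v\,d\mu.$$
These norms decrease with $j$, and $\|v\|_{\alpha',j}\le Ce^{Cd(\alpha,\alpha')}\|v\|_{\alpha,j}$.

Taking $v=\xi_Z$ defines a linear map $u_\alpha=u_\alpha^j:\mathfrak g\to\mathcal H_j^*$. By the divergence theorem it depends linearly on $1_E$. If $E$ moves with normal velocity $v$, then
$$|\dot u_\alpha^j|\le C\|v\|_{\alpha,j-1},\tag{3.2}$$
because $\varphi\mapsto\operatorname{div}(\varphi Z)$ is bounded from $\mathcal H_j$ to $\mathcal H_{j-1}$.

### Windows and weights

A *window of level $j$* is a tuple $\beta=(\alpha,p_0,\dots,p_j,y,r)$. Here $p_0,\dots,p_j\in B_s(z)$ span a $j$-plane $V$, and $(y,r)\in V\times\mathbb R_+$. Let $\pi_\alpha$ be the probability measure on $B_s(z)$ with density proportional to
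$$\exp\Bigl(-\sqrt{1+|u_\alpha Z_p|^2/\delta_j'^2}\Bigr).$$

Fix a smooth similarity-invariant cutoff in $\beta$. It equals $1$ when the simplex $(p_k)$ has volume at least $cs^j$, $|y-z|\le3s$ and $s/2\le r\le3s$. It vanishes unless slightly weaker inequalities hold. Multiply it by a cutoff in $z$, compactly supported in $\Omega$ and equal to $1$ on a fixed neighbourhood of $K$. Multiply it also by a cutoff in $s$, supported in $[r_1,r_0]$ and equal to $1$ on $[2r_1,r_0/2]$. Call the result $\vartheta(\beta)$.

Let $\sigma$ be smooth and nonincreasing, with $\sigma=1$ on $(-\infty,\frac14]$ and $\sigma=0$ on $[\frac12,\infty)$. The weight on windows of level $j$ is
$$dw=\vartheta\;\sigma\Bigl(\operatorname{tr}\bigl(1+\tfrac{u_\alpha^*u_\alpha}{\delta_j''^2}\bigr)^{-1}-j-1\Bigr)\prod_{k=0}^j\Bigl[\sigma\Bigl(\tfrac{|u_\alpha Z_{p_k}|^2}{\delta_j'^2}\Bigr)\pi_\alpha(dp_k)\Bigr]\frac{dy\,dr}{s^{j+1}}\,s^nd\alpha.$$
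On the support of these cutoffs, $|u_\alpha Z|\lesssim\delta_j'|Z|_\alpha$ for $Z\in\mathfrak g_V$. Moreover, the $(j+2)$-nd smallest singular value of $u_\alpha$ is at least $\delta_j''/2$. Hence
$$\operatorname{dist}_\alpha(Z,\mathfrak g_V)\lesssim\bigl(\|\xi_Z\|_{\alpha,j}+\delta_j'|Z|_\alpha\bigr)/\delta_j''\qquad(Z\in\mathfrak g).\tag{3.3}$$

### Test fields

Define
$$\theta(x,r)=\sigma_1(f(x,c_0r))\;\sigma\Bigl(C\int_{2r}^{r_0/\delta}f(x,t)\frac{dt}t\Bigr).$$
Since $f$ is Lipschitz in $\log t$, we can choose $C$ so that $\theta(x,r)\ne0$ implies $\theta(x,r')=0$ for $r'\le c_0r/4$. So, for *every* measurable $E$, only a bounded range of $\log r$ occurs at each point. We call this *bounded overlap*. For an almost minimizer, $\theta(x,r)\ne0$ implies $\rho(x)\approx r$.

Let $y_V(x)$ be the projection of $x$ to $V$, and write $x=y_V+r_V\hat r$ with $|\hat r|=1$. Fix a radial mollifier $\eta\ge0$ on $\mathbb R^{j+1}$. For $a\in\mathcal P(V)$ put
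$$\hat Y_a=\theta(x,r_V)\,r_V\,a(\hat r),\qquad\eta_\beta=\tau_j^{-j-1}\eta\Bigl(\frac{(y_V-y,\ r_V-r)}{\tau_jr}\Bigr),\qquad Y_{\beta,a}=r^{-n}\eta_\beta\hat Y_a.$$

Let $\Pi(x)$ be the orthogonal projection onto the span of $\hat r$ and the directions of $V$. Put
$$P_V(E)=\int\bigl(1-\tfrac12|\Pi\nu|^2\bigr)d\mu.$$
By the coarea formula, $P_V$ agrees up to $O(|\Pi\nu|^4)$ with the integral of the areas of the spherical slices $\{(y_V,r_V)=\text{const}\}$.

Let $L_\beta(a)$ be the first variation of $P_V$ along $Y_{\beta,a}$. Let $L_\beta'(Y)(a)$ be its derivative when $E$ flows along a smooth field $Y$, with $Y_{\beta,a}$ held fixed. Let $A_\beta$ be the symmetric part of $(a,a')\mapsto L_\beta'(\hat Y_{a'})(a)$. For $e\in\mathbb R^N$ put
$$m_\beta(e)(a)=r^{-2}\int\xi_e\langle Y_{\beta,a},\nu\rangle\,d\mu.$$
All these quantities are integrals $\int G(x,\nu)\,d\mu$ with $G$ smooth. So they are defined for every set of finite perimeter.

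Let $T_\beta=T(A_\beta)$, where $T:\mathbb R\to[0,1]$ is smooth, $T=1$ on $(-\infty,-2c_1]$ and $T=0$ on $[-c_1,\infty)$. Let $\Gamma_\beta$ be the orthogonal projection of $\mathcal P(V)\oplus\mathcal H_j^*\oplus\mathbb R^N$ onto the orthogonal complement of
$$\bigl\{\bigl(T_\beta m_\beta(e),\ \tau_ju_\alpha e,\ \tau_j\delta_j''e/s\bigr):e\in\mathbb R^N\bigr\}.\tag{3.4}$$
Define
$$B_\beta l=\bigl(\Gamma_\beta(T_\beta l,0,0),\ \tau_jl\bigr),\qquad l\in\mathcal P(V).$$
This operator keeps the negative directions and nearly discards the translations.

### The functional

By descending induction on $j$, define functions $R_j(Y)$ of an auxiliary vector field $Y$. With $R_{>j}=\sum_{i>j}R_i$, put
$$\ell_\beta(Y)(a)=L_\beta(a)+L_\beta'(Y)(a)+DR_{>j}(Y)[Y_{\beta,a}],$$
$$R_j(Y)=-\delta_j^2\int\Psi\bigl(B_\beta\ell_\beta(Y)/\delta_j\bigr)\,dw(\beta).\tag{3.5}$$
Here $D$ differentiates in $Y$, with $E$ fixed. Finally put
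$$\mathcal R(E)=\sum_jR_j(0).$$

Unwinding the recursion expresses $\mathcal R$ in terms of the *data* $u_\alpha$, $L_\beta$, $A_\beta$, $m_\beta$ and $L'_{\beta'}(Y_{\beta,a})$. By bounded overlap, the contribution of a ball $\alpha$ involves only data at bounded hyperbolic distance from $\alpha$.

If $E$ satisfies a fixed dimensional bound on area ratios at these scales, the integrals among the data are $O_\kappa(1)$ in scale-invariant units. For general $E$, we truncate them smoothly outside this range. By Lemma 4, the truncation is inactive at and near a minimizer.

## 4. Estimates for minimizers

**Lemma 4.** *For small $\delta$, the functional $P+\int_Eh+\mathcal R$ has a minimizer $E$. It satisfies (3.1) with $\varepsilon=o(1)$, and $\mu_E(B_t)\le Ct^n$ for $t\le r_0/\delta$.*

*Proof.* The density of $\mathcal R$ with respect to $s^nd\alpha$ is $O_\kappa(\delta)$-Lipschitz in the data. It vanishes when the integrals among the data vanish. Bounded overlap therefore gives $|\mathcal R(E)|\le O_\kappa(\delta)P(E)$.

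Suppose $E\triangle F\subset B_t(x_0)$. For balls with $s+|z-x_0|\lesssim t$, estimate the two densities separately in the same way. For the other balls, $u_\alpha$ changes by $O\bigl((t/s)^N\langle(z-x_0)/s\rangle^{-4N}\bigr)$. The function $\theta$ and its scaled derivatives change by $O\bigl(t^N(s+|z-x_0|)^{-N}\bigr)$. Summing with bounded overlap gives
$$|\mathcal R(E)-\mathcal R(F)|\le O_\kappa(\delta)\Bigl(t^n+\int\min\bigl(1,t/|x-x_0|\bigr)^N\,d(\mu_E+\mu_F)\Bigr).\tag{4.1}$$

Let $E_k\to E$ be a minimizing sequence, with $\mu_{E_k}\rightharpoonup\mu_E+\mu'$ and $\mu'\ge0$. Then $u_\alpha$ and $\theta$ converge. Extend an integrand $G$ one-homogeneously in $\nu$. The functions $C\|G\|_{C^2}|\nu|\pm G$ are convex. So lower semicontinuity bounds the limiting error in $\int G\,d\mu$ by $C\|G\|_{C^2}\mu'(\operatorname{supp}G)$. The limiting error in $\mathcal R$ is thus at most $O_\kappa(\delta)\mu'(M)$, and $E$ is a minimizer.

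Its total perimeter is bounded independently of $\delta$. Compare $E$ with $E\setminus B_t$ and use (4.1). The supremum $\Theta$ of the area ratios, over radii between any $t_0>0$ and $c/(1+\sup|h|)$, satisfies $\Theta\le C+o(1)\Theta$. This bounds the area ratios, and (4.1) now gives (3.1). ∎

From now on $E$ is this minimizer, so Lemma 1 applies.

**Lemma 5.** *Near a point $x$ with $\rho(x)>0$, the boundary $\Sigma$ is of class $C^{20}$, with uniform estimates at scale $\rho(x)$. As $\delta\to0$, blow-ups converge in $C^{19}$ on the regular part of their limits.*

*Proof.* Consider a competitor with area $O(t^n)$ in a ball of radius $t\le c\rho(x)$ near $x$. The second factor in $\theta$ ensures that, for both sets, the only test fields meeting this ball have scale comparable to $\rho(x)$.

Expand $\mathcal R$ to first order in the integrals among the data. The remainder and the change due to moments are $O_\kappa(t^{n+1}/\rho(x))$. So $E$ minimizes, up to this error, an elliptic integrand which is $O_\kappa(\delta)$-close to area together with its scaled derivatives.

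The excess is small at sufficiently small fixed multiples of $\rho(x)$. The $\varepsilon$-regularity theorem for almost minimizers of elliptic integrands [DS] gives $C^{1,\gamma}$ estimates there. The Euler–Lagrange equation and Schauder theory give higher estimates, uniformly in $\delta$. So blow-ups converge in $C^{20}$ to minimal graphs. For small $\delta$, the bounds are therefore independent of the other parameters. ∎

Call a window *active* if it lies in the supports of all the cutoffs defining $w$ and its test fields are not all zero. Other windows contribute nothing to $\mathcal R$ or to its derivatives at $E$.

At an active window, blow-ups converge as $\delta\to0$ to minimizers invariant under $\mathfrak g_V$. The slices of such a limit are minimal, and the second variation of $P_V$ is computed slice by slice. Thus, with $v=\langle Y,\nu\rangle$ and in units $s=1$,
$$L_\beta'(Y)(a)=\int k_\beta(a)\,v\,d\mu,\qquad k_\beta(a)=r^{-n}\eta_\beta\,J\langle\hat Y_a,\nu\rangle+o(1).\tag{4.2}$$
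Here $J$ is the Jacobi operator of the limiting slices, and $k_\beta(a)$ is supported in $\operatorname{supp}Y_{\beta,a}$. The essential point is that *no derivative of $\eta_\beta$ occurs in the main term*. In particular
$$\int\bigl(|k_\beta|+|Y_\beta|\bigr)d\mu\le C,\qquad\int\bigl(|k_\beta(x)|+|Y_\beta(x)|\bigr)dw(\beta)\le C.\tag{4.3}$$

By (4.2), we may regard $R_j$ and $\ell_\beta$ as functions of a bounded function $v$ on $\Sigma$. From now on, they and their derivatives are evaluated at $v=0$. Define $F_j$ by $DR_j[v]=\int F_jv\,d\mu$. The chain rule and the symmetry of $D^2R_{>j}$ give
$$F_j=\int k_\beta(b_\beta)\,dw+DF_{>j}[W_j],\tag{4.4}$$
where
$$b_\beta=-\delta_jB_\beta^*\nabla\Psi(B_\beta\ell_\beta/\delta_j),\qquad W_j=\int\langle Y_{\beta,b_\beta},\nu\rangle\,dw.$$

When $E$ actually moves with normal velocity $v$, we split the change of the data into two parts. The *fast* part is $\dot L_\beta=\int k_\beta v\,d\mu$, which is what $D$ differentiates. The *slow* part is everything else.

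Let $\mathcal N_j(x)$ be the union of all chains of at most $C$ consecutively intersecting supports of test fields of active windows of level at least $j$, starting at $x$. Define $\mathcal N_j(\beta)$ in the same way, starting with $\beta$. These sets lie in a region $U_\alpha=\{|x-z|\le Cs,\ \rho\ge cs\}$, where $\alpha=(x,\rho(x))$ or $\alpha$ is the ball of $\beta$. Put
$$[v]_{\alpha,j}=\|v\|_{\alpha,j-1}+s^{-N}\int_{U_\alpha}|v|\,d\mu\ \lesssim\ s^{-N}\int\Bigl\langle\frac{x-z}s\Bigr\rangle^{-4N-1}|v|\,d\mu.\tag{4.5}$$

**Lemma 6.** *Work in units $s=1$, and hold the kernels in (4.4) fixed. The quantities $F_j(x)/\delta_j$ and $\Psi(B_\beta\ell_\beta/\delta_j)\,dw$ are bounded, the latter relative to $dw$ with its cutoffs replaced by the indicators of their supports. In their derivatives of any fixed order:*

- *each fast derivative costs a factor $\lesssim\delta_j^{-1}\sup_{\mathcal N_j}|v|$;*
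- *each slow derivative costs a factor $\lesssim\kappa_j\delta_j^{-1}[v]_{\alpha,j}$.*

*Moreover $|F_j|\le C_\Lambda\delta_j$ and $|DF_j[v]|+|D\ell_\beta[v]|\le C_\Lambda\sup_{\mathcal N_j}|v|$.*

*Proof.* Use descending induction on $j$. By (4.3) and the hypothesis for $F_{>j}$, the $k$-th fast derivative of $\ell_\beta$ is $O(\delta_{j+1}^{1-k})$ for $k\ge1$. So the $k$-th fast derivative of $b_\beta$ is $O(\delta_j^{1-k})$ for $k\ge0$. Insert this into (4.4) and use (4.3).

The bounds for $F_j$ and $DF_j$ use only $|\nabla\Psi|\le1$ and $|D^2\Psi|\le2\Lambda$, apart from the term $D^2F_{>j}[W_j,v]=O(\kappa)\sup|v|$. So they are independent of $\omega$.

There are five sources of slow dependence.

1. The higher levels are covered by induction.
2. Each derivative of the cutoffs, or of the logarithmic density of $\pi_\alpha$, with respect to $u_\alpha$ costs $1/\delta_j'=\kappa_j/\delta_j$. Now use (3.2).
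3. The data $A_\beta$ and $m_\beta$ change at rate $O(\tau_j^{-C})[v]_{\alpha,j}$. The linear map in (3.4) has least singular value at least $\tau_j\delta_j''$. Wherever a derivative of $\Psi$ is nonzero, $|\ell_\beta|\lesssim\delta_j/\tau_j$. So each derivative through $B_\beta$ costs $\tau_j^{-C}/\delta_j''$. This is at most $\kappa_j/\delta_j$ if $q$ is large.
4. The change of $\theta$ changes $L_\beta$ at rate $o(1)[v]_{\alpha,j}$, since the limiting slices are minimal.
5. The numbers $L'_{\beta'}(Y_{\beta,a})$ enter $\ell_\beta$ with coefficients $O_\kappa(\delta)$. Their derivatives cost $O_\kappa(1)\ll\kappa_j/\delta_j$. ∎

We record three consequences.

First, the slow first variation at $\alpha$ is $O(\delta)s^n[v]_{\alpha,j}\,d\alpha$. Active balls satisfy $s+|x-z|\gtrsim\rho(x)$. Summing with (4.5), we obtain the Euler–Lagrange equation
$$H+\sum_jF_j=O(\delta/\rho).\tag{4.6}$$

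Second, rescale so that $v$ is supported in a bounded region where $\rho\approx1$. Then
$$D^2R_j[v,v]=-\int D^2\Psi\bigl(B_\beta D\ell_\beta[v],B_\beta D\ell_\beta[v]\bigr)dw+O(\kappa)\sup|v|^2\le C_\Lambda\omega\sup|v|^2.\tag{4.7}$$

Third, let $E_t$ be the flow of a field with bounded derivatives and such a support, with normal component $v$. Then
$$\frac{d^2}{dt^2}\Big|_{t=0}\mathcal R(E_t)=\sum_jD^2R_j[v,v]+O(\kappa).\tag{4.8}$$
Indeed, terms with a slow derivative are $O(\kappa)$, and the second derivatives of the data contribute $O_\kappa(\delta)$. Distant balls are summable by (4.5).

**Lemma 7.** *Let $\alpha$ be centred near $K$, with $\delta^{-2}r_1\le s\le\delta^2r_0$. In units $s=1$, for $-1\le j\le n-7$ and $Z\in\mathfrak g$,*
$$\sup_{U_\alpha}|\xi_Z|+\|\nabla\xi_Z\|_{L^{2n}(U_\alpha)}\lesssim\|\xi_Z\|_{\alpha,j}+\delta_j|Z|_\alpha.$$

*Proof.* For $Z=bx+e$ and $\xi=\xi_Z$ we have
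$$\Delta\xi+|\mathrm{II}|^2\xi=Z^\top\!\cdot\nabla H+bH.$$
Work near $x\in\Sigma$, in the units of $\gamma=(x,\rho(x))$, with $d(\alpha,\gamma)\le\log(1/\delta)$. By (4.6), $H=-F_{>j}+O(\delta_j)$. The last term contributes a function and the divergence of a vector field, both $O(\delta_j|Z|_\gamma)$.

In this range, $F_{>j}$ transforms as a curvature under similarities. Hence $Z^\top\!\cdot\nabla F_{>j}+bF_{>j}$ is minus its variation under the normal velocity $\xi$. By Lemma 6, this variation is $O(\sup_{U_\gamma}|\xi|+\|\xi\|_{\gamma,j})$, apart from the variation of the kernels.

The kernels contribute $O_\kappa(\delta)(\|\xi\|_{C^4}+\|\xi\|_{\gamma,j})$. Since $\|\xi\|_{C^8}\lesssim|Z|_\gamma$, interpolation bounds the first of these terms by $\sup|\xi|+\delta|Z|_\gamma$. Interior estimates now give
$$\|\xi\|_{W^{1,2n}(B_c(x))}\lesssim\sup_{U_\gamma}|\xi|+\|\xi\|_{\gamma,j}+\delta_j|Z|_\gamma.\tag{4.9}$$

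Compare $\xi(x)$ with a smooth average of $\xi$ over a small ball, using Morrey's inequality. For each $\lambda>0$ we get
$$|\xi(x)|\le\lambda\sup_{U_\gamma}|\xi|+C(\lambda,\Lambda,\omega)\bigl(\|\xi\|_{\gamma,j}+\delta_j|Z|_\gamma\bigr).$$
Multiply by $e^{-C'd(\alpha,\gamma)}$, with $C'$ a large dimensional constant, and take the supremum over $x$. For small $\lambda$, the first term on the right is absorbed. At the edge of the range of $\gamma$, use the trivial bound $|\xi|\lesssim e^{d(\alpha,\gamma)}|Z|_\alpha$, which contributes $O(\delta)|Z|_\alpha$. This proves the supremum bound, and (4.9) gives the rest. ∎

## 5. Monotonicity

Suppose that $\rho(p)=0$ for some $p\in K$. Take $p=0$, and put $\xi=\langle x,\nu\rangle$ and
$$\Xi(R)^2=R^{-n-2}\int\langle x/R\rangle^{-3N}\xi^2\,d\mu.$$

**Lemma 8.** *There is $R\in I=[\delta^{-4}r_1,\delta^4r_0]$ with $\Xi(R)\lesssim\delta$.*

*Proof.* Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Put
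$$\chi(x)=\chi_0(|x|^2/R^2),\qquad\chi_\beta=\chi_0\bigl((|y|^2+r^2)/R^2\bigr).$$
Write $\mathcal R=\int\mathcal R_\beta$, where the integral runs over the windows of all levels. Define
$$\mathcal W(R)=R^{-n}\Bigl(\int\chi\,d\mu+\int\chi_\beta\mathcal R_\beta\Bigr).$$
This function is bounded.

The first variation of the full functional along $\chi x$ vanishes. By scale invariance, the variation of $\int\chi_\beta\mathcal R_\beta$ along the field $x$ is $(n-R\partial_R)\int\chi_\beta\mathcal R_\beta$, apart from the cutoff at $s\approx r_1$. Together with the usual computation for area, this gives
$$R\,\mathcal W'(R)=2R^{-n-2}\int|\chi_0'|\,\xi^2d\mu+R^{-n}\int\dot{\mathcal R}_\beta\bigl[(\chi-\chi_\beta)\xi\bigr]+O(\delta^2).\tag{5.1}$$
Here $\dot{\mathcal R}_\beta[v]$ is the variation with normal velocity $v$. By Lemma 1(3), active balls within $O(R)$ of $0$ with $s\le\delta^{-2}r_1$ have total $s^nd\alpha$-measure $O(\delta^6R^n)$. They and the bottom cutoff are absorbed in $O(\delta^2)$.

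We estimate the middle term of (5.1). Consider first the balls with $s+|z|\ge CR$. Since $\rho(x)\lesssim|x|$, the sets $\mathcal N_j(\beta)$ miss $\operatorname{supp}\chi$. These balls contribute only slow terms, whose sum is $O(\delta R^n\Xi)$ by (4.5).

For the remaining balls put
$$\Xi_\alpha=R^{-1}s^{-n}\int\Bigl\langle\frac{x-z}s\Bigr\rangle^{-4N}|\xi|\,d\mu.$$
Since $|\chi-\chi_\beta|\lesssim(s+|x-z|)/R$, the slow term is $O(\delta\,\Xi_\alpha)s^nd\alpha$.

For the fast term, Lemma 7 with $j=-1$ gives $\sup_{U_\alpha}|\xi|\lesssim R(\Xi_\alpha+\delta)$. For an active window of level $i$ near $\alpha$, (3.3) gives $\operatorname{dist}(0,V)\lesssim R(\Xi_\alpha+\delta_i')/\delta_i''$. Also
$$|x|^2=|y_V|^2+r_V^2+O\bigl(r_V\operatorname{dist}(0,V)\bigr).$$
Applying this along each chain, we get
$$\sup_{\mathcal N_j(\beta)}|\chi-\chi_\beta|\lesssim\frac sR\bigl(\kappa_j+\min(1,\Xi_\alpha/\delta_j'')\bigr).$$
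By Lemma 6, the fast term is bounded by a constant times
$$\delta_j\bigl(\kappa_j+(\Xi_\alpha/\delta_j'')^{1/2}\bigr)(\Xi_\alpha+\delta)\,s^nd\alpha\ \lesssim\ \delta^{1/2}(\Xi_\alpha+\delta)^{3/2}s^nd\alpha.$$
Here we used $\kappa_j\delta_j=\delta$ and $\delta_j^2/\delta_j''\le\delta$.

Fix a dyadic range of $s$. The active balls have $s^nd\alpha$-measure $O((s/R)^3R^n)$ by Lemma 1(3). Jensen's inequality gives $\int\Xi_\alpha^2s^nd\alpha\lesssim R^n\Xi^2$. Hölder's inequality therefore gains a factor $(s/R)^{3/4}$, and we can sum over the dyadic ranges. Thus
$$R\,\mathcal W'(R)\ge2R^{-n-2}\int|\chi_0'|\,\xi^2d\mu-O\bigl(\delta^{1/2}(\Xi+\delta)^{3/2}\bigr).$$

Integrate against $dR/R$ over $I$, whose logarithmic length is $\delta^{-2}$. By Fubini and $|\xi|\le|x|$, the integral of the first term on the right controls $\int_I\Xi^2\,dR/R$, up to an additive constant. Young's inequality absorbs the error. So the logarithmic average of $\Xi^2$ over $I$ is $O(\delta^2)$. ∎

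## 6. Instability

We now contradict minimality at the scale given by Lemma 8. Rescale so that $R=1$, and put $\alpha_0=(0,1)$. Then $\|\xi_{Z_0}\|_{\alpha_0,-1}\lesssim\delta=\kappa\delta_0$.

Let $j\le n-7$ be maximal such that some $(j+1)$-dimensional subspace of $\mathfrak g$ satisfies
$$\|\xi_Z\|_{\alpha_0,j-1}\le\kappa^{1/2}\delta_j|Z|.$$
The value $j=0$ qualifies. The subspace contains a $j$-dimensional space $V_0$ of translations. Therefore
$$\|\xi_Z\|_{\alpha_0,j-1}\lesssim\kappa^{1/2}\delta_j|Z|\qquad(Z\in\mathfrak g_{V_0}).\tag{6.1}$$
Since $\rho(0)=0$, the set $E$ is $o(1)$-close to a $V_0$-cone. Let $Q$ be the form of this cone from Lemma 2.

The $(j+2)$-nd smallest singular value of $u^j_{\alpha_0}$ is at least $\kappa^{-1/2}\delta_j''$. For $j<n-7$, this is the maximality of $j$. For $j=n-7$, it follows by compactness, since a singular minimizing cone cannot have $n-6$ independent translation symmetries.

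Call a window *nearby* if its ball is within a sufficiently large fixed distance of $\alpha_0$. By (3.3) and (6.1), bounded parts of $V_0$ lie within $O(\kappa_j^{q-1})$ of the plane of every nearby active window of level at least $j$. Hence $(y_{V_0},r_{V_0})$ varies by $O(\kappa)$ on the nearby sets $\mathcal N_j$.

A nearby active window of level $j$ is $O(\kappa_j^{q-1})$-close to a *centred* window, meaning one with plane $V_0$. We identify $\mathcal P(V)$ with $\mathcal P(V_0)$ by a correspondingly small rotation. For bounded $y\in V$, the offset $e=y_{V_0}(y)-y$ satisfies
$$|e|\lesssim\delta_j'/\delta_j'',\qquad\|\xi_e\|_{\alpha,j}\lesssim\delta_j'.\tag{6.2}$$
In Steps 1 and 2, integrals against $dw$ run over the nearby windows of level $j$.

### Step 1. The equation for $\ell_\beta$

We claim that
$$B_\beta\ell_\beta=-B_\beta\int F_j\langle Y_\beta,\nu\rangle\,d\mu+\mathcal E_\beta,\qquad\int|\mathcal E_\beta|\,dw\lesssim\kappa^{1/2}\delta_j.\tag{6.3}$$

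Differentiating the definition of $P_V$ shows that its first variation has density
$$H-\operatorname{tr}(\Pi\,\mathrm{II})-(n-j-1)\frac{\langle\hat r,\nu\rangle}{r_V}+O(|\Pi\nu|^2),$$
where $\mathrm{II}$ is extended by zero in the normal direction. To obtain $\ell_\beta$, add $F_{>j}$ and integrate against $\langle Y_\beta,\nu\rangle$. We treat the terms in turn.

By (4.6), $H+F_{>j}=-F_j+O(\delta_{j-1})$. By Lemma 7, $|\Pi\nu|\lesssim\delta_j'$, so the quadratic term is $o(\delta)$.

The range of $\Pi$ has the uniformly independent basis $Z_{p_k}=Z_k^0+e_k$, where $Z_k^0\in\mathfrak g_{V_0}$ and $e_k$ satisfies (6.2). Since $\mathrm{II}(Z,\cdot)=\nabla\xi_Z$,
$$|\operatorname{tr}(\Pi\,\mathrm{II})|\lesssim\sum_k|\nabla\xi_{Z_k^0}|+\sum_{k,l}|e_k|\,|\nabla\xi_{e_l}|.$$
Apply Lemma 7 at level $j-1$ to the first sum, and at level $j$ to the second. The $L^1$ norm is $O(\kappa^{1/2}\delta_j+\delta_j'^2/\delta_j'')=O(\kappa^{1/2}\delta_j)$. This suffices after integration in $(y,r)$.

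Finally, the term with $\langle\hat r,\nu\rangle$ contributes $-(n-j-1)m_\beta(e)+O(\kappa^{1/2}\delta_j+\tau_j\delta_j')$, where $e$ is the offset of $y$. By (3.4), (6.2) and Lemma 7,
$$|B_\beta m_\beta(e)|\lesssim\tau_j\delta_j'\le\kappa\delta_j.$$
This proves (6.3).

### Step 2. Most windows lie in the quadratic zone of $\Psi$

Fix a cutoff $0\le\zeta\le1$ on $V_0\times\mathbb R_+$, with compact support and equal to $1$ near $\{|y|\le1,\ 1\le r\le2\}$. Let $\zeta_\beta$ be its value at the centred window close to $\beta$. Put
$$t_\beta=|B_\beta\ell_\beta|/\delta_j,\qquad W^{(k)}=\int\zeta_\beta^k\langle Y_{\beta,b_\beta},\nu\rangle\,dw.$$
Then $|W^{(k)}|\le C\delta_j$. Pair (6.3) with $\delta_j\zeta_\beta^2\nabla\Psi(B_\beta\ell_\beta/\delta_j)$ and integrate. We get
$$\delta_j^2\int\zeta_\beta^2\,t_\beta\psi'(t_\beta)\,dw=\int F_jW^{(2)}d\mu+O(\kappa^{1/2}\delta_j^2).\tag{6.4}$$

Insert (4.4) on the right. Since $\zeta$ varies by $O(\kappa)$ on each $\mathcal N_j$, we may move one factor of $\zeta$ from one argument to the other, with error $O(\kappa\delta_j^2)$. The term with $DF_{>j}$ becomes
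$$D^2R_{>j}[W^{(1)},W^{(1)}]\le C_\Lambda\omega\delta_j^2,$$
by (4.7).

In the other term, replace each window by its centred version. The relative error is $O(\tau_j^{-C}\kappa_j^{q-1})=O(\kappa)$. By (4.2), this term becomes
$$\int Q(\bar b(y,r))\,r^{n-j-1}dy\,dr+O(\kappa\delta_j^2),\qquad\bar b=\int\zeta_\beta\,r_\beta^{-n}\eta_\beta\,b_\beta\,dw.$$
We have $A_\beta=Q+O(\kappa)$, and $b_\beta$ lies within $O(\tau_j\delta_j)$ of $T_\beta a$ for some $|a|\le\delta_j$. So $\bar b$ lies within $O(\kappa\delta_j)$ of the negative spectral subspace of $Q$. This term is therefore bounded above by $O(\kappa\delta_j^2)$.

Thus the left side of (6.4) is at most $C_\Lambda\omega\delta_j^2$. By (6.3), $t_\beta\le C_\Lambda+|\mathcal E_\beta|/\delta_j$. Also $t\psi'(t)\ge1/(4\Lambda)$ on $[1/(2\Lambda),1/\omega]$. We conclude that
$$w\bigl\{\beta:\zeta_\beta=1,\ t_\beta>1/(2\Lambda)\bigr\}\le C_\Lambda\omega.\tag{6.5}$$

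### Step 3. A family of windows and a test field

Let $d(\alpha,\alpha_0)\le1/10$. Write $p=y+e$, with $y\in V_0$ and $e\perp V_0$. By (6.1), the density of $\pi_\alpha$ is comparable to a constant times $\exp(-|u_\alpha e|/\delta_j')$. By the singular value bound, $|u_\alpha e|\gg\delta_j'|e|$.

It follows that, with probability at least $c$, independent points $p_0,\dots,p_j$ are well spread and satisfy $|u_\alpha Z_{p_k}|\le\delta_j'/2$. The trace cutoff equals $1$ for these $\alpha$.

Let $\mathcal B$ consist of these choices of $(\alpha,p_0,\dots,p_j)$, together with all $(y,r)$ such that $|y|\le1$ and $1\le r\le2$. All cutoffs in $w$ equal $1$ on $\mathcal B$, and $c\le w(\mathcal B)\le C$.

Fix a centred window $\beta_0$ in this range. By Lemma 2, $T_{\beta_0}$ is the identity on a space of dimension at least $N-j$. The spectral subspace in fact contains a direction that annihilates all the transverse translations, as we now check.

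The $V_0$-cone has $N-j$ negative directions by Lemma 2, and the count in its proof gives one more:
$$(N-k+1)+(k-j)=N-j+1.$$
We fix $c_0$, $c_1$ and $D$ in Lemma 2 for all these $N-j+1$ directions. The cutoff and approximation argument is unchanged. Since $\dim V_0^\perp=N-j$, there is a unit vector $a_0$ with
$$T_{\beta_0}a_0=a_0,\qquad Q(a_0)\le-c_1,\qquad m_{\beta_0}(e)(a_0)=0\quad\text{for all }e\perp V_0.$$
For $e\in V_0$, Lemma 7 gives $|m_{\beta_0}(e)|\lesssim\delta_j|e|$.

The test fields of the other centred windows are obtained from those of $\beta_0$ by similarities generated by $\mathfrak g_{V_0}$. By (6.1) and Lemma 7, this changes $A_\beta$, and changes $m_\beta$ up to its scaling factor, by $O(\tau_j^{-C}\delta_j)$.

Passing from a centred window to a window of $\mathcal B$ changes $A_\beta$ by $O(\tau_j^{-C}\kappa_j^{q-1})$. It changes $m_\beta(e)$ by the same factor times $\sup|\xi_e|\lesssim|u_\alpha e|+\delta_j|e|$. For large $q$ we obtain, on $\mathcal B$,
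$$|T_\beta a_0-a_0|\lesssim\kappa_j^3,\qquad|m_\beta(e)(T_\beta a_0)|\lesssim\kappa_j^3\bigl(|u_\alpha e|+\delta_j''|e|\bigr)\quad(e\in\mathbb R^N).$$
Since $\tau_j=\kappa_j^2$, the projection of $(a_0,0,0)$ to the space (3.4) is $O(\kappa)$. Hence
$$|B_\beta l|\ge|l(a_0)|-O(\kappa)|l|\qquad(\beta\in\mathcal B).\tag{6.6}$$

### Step 4. The second variation

Fix a nonzero cutoff $\zeta_1(y,r)\ge0$ supported in $\{|y|<1,\ 1<r<2\}$. Using the plane $V_0$, put $Y=\zeta_1\hat Y_{a_0}$ and $v=\langle Y,\nu\rangle$.

For each $(\alpha,p_0,\dots,p_j)$ occurring in $\mathcal B$, (4.2) and (4.7) give
$$\int\zeta_1\,D\ell_\beta[v](a_0)\,r^{n-j-1}dy\,dr=Q(a_0)\int\zeta_1^2\,r^{n-j-1}dy\,dr+D^2R_{>j}[v,v]+O(\kappa)\le-c+C_\Lambda\omega.$$
Let $\mathcal B'=\{\beta\in\mathcal B:t_\beta\le1/(2\Lambda)\}$. Use (6.5), the bound $|D\ell_\beta[v]|\le C_\Lambda$, Cauchy–Schwarz and (6.6). If $\omega$ is small in terms of $\Lambda$, we get
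$$\int_{\mathcal B'}|B_\beta D\ell_\beta[v]|^2dw\ge c,$$
with $c$ independent of $\Lambda$.

On $\mathcal B'$ the Hessian of $\Psi$ is $\Lambda$ times the identity. The second variation of $P+\int_Eh$ along $Y$ is at most $C$. By (4.7) and (4.8), the second variation of the full functional is at most
$$C-c\Lambda+C_\Lambda\omega+O(\kappa).$$
This is negative by our order of choices, which contradicts minimality. So $\rho>0$ on $K$. Together with Lemma 4, this proves Proposition 3. ∎

## 7. Global regularization

**Theorem 9.** *For every sufficiently small $\varepsilon>0$ there is $\varepsilon_0=\varepsilon_0(n,\varepsilon)>0$ with the following property. Every $\varepsilon_0$-minimizing set $E_0$ in a closed Riemannian $N$-manifold is an $L^1$ limit of sets that are regular everywhere and are $\varepsilon$-minimizing below a common scale.*

*Proof.* Use the barycentric subdivision of a fine triangulation to cover $M$ by $N+1$ compact sets, each contained in a disjoint union of small coordinate domains. We treat these compact sets one at a time. At each step, we replace the metric by one that is $\varepsilon_0$-close in $C^0$ and flat near the compact set $K$. This changes almost-minimality constants by $C\varepsilon_0$.

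Suppose that $E_0$ is $\varepsilon_0$-minimizing below $r_*$, and let $r'\ll\varepsilon_0r_*$. Apply Proposition 3, with error $\varepsilon_0$, to a smooth function $h$ with $|h|\le1/r'$ that is very close in $L^1$ to $(1-2\cdot1_{E_0})/r'$. The resulting set $E$ is regular on $K$. In every ball $B_t$ it minimizes
$$P(E)+|E\triangle E_0|/r'$$
up to $C\varepsilon_0t^n$.

Put $m(t)=|(E\triangle E_0)\cap B_t|$. Exchange $E$ and $E_0$ inside a sphere of radius in $[t,2t]$, chosen by the coarea formula. Adding the two comparison inequalities gives
$$m(t)\le C(r'/t)\,m(2t)+C\varepsilon_0r't^n.$$
Iterating downwards from scale $r_*$ gives $m(t)\le C\varepsilon_0r'(t+r')^n$ for $t\le r_*/8$. In particular $E\to E_0$ in $L^1$ as $r'\to0$.

For $t\ge\varepsilon_0^{1/(2N)}r'$ we have $m(t)\le C\varepsilon_0^{1/2}t^N$. The same exchange then transfers almost minimality from $E_0$ to $E$, with error $C\varepsilon_0^{1/2}t^n$. For smaller $t$, the volume term is at most $C\varepsilon_0^{1/(2N)}t^n$. So $E$ is $C\varepsilon_0^{1/(2N)}$-minimizing below $cr_*$.

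For small $r'$, regularity on the compact sets already treated persists, by Lemma 1. There are only $N+1$ steps, so a sufficiently small $\varepsilon_0$ gives the result. ∎

## 8. Positive scalar curvature

**Lemma 10.** *On the regular part of the boundary of a member of $\mathfrak M$, every compactly supported $\phi$ satisfies*
$$\int\bigl(|\mathrm{II}|^2+c\varrho^{-2}\bigr)\phi^2\le2\int|\nabla\phi|^2.$$

*Proof.* The regular part is connected [BG]. Suppose that $\varrho(x)=1$ at a boundary point $x$. Then the boundary is not flat. So its part in $B_{1/2}(x)$ lies in a connected, relatively compact regular domain $U$ on which $\mathrm{II}\not\equiv0$. The Poincaré inequality gives
$$\int_{B_{1/2}(x)}\phi^2\le C\int_U|\nabla\phi|^2+|\mathrm{II}|^2\phi^2.$$
By compactness of $\mathfrak M$, we may take $C$ uniform and $U\subset B_C(x)\cap\{\varrho\ge c\}$. Rescale, sum over a Whitney cover, and use the stability inequality $\int|\mathrm{II}|^2\phi^2\le\int|\nabla\phi|^2$. ∎

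**Theorem 11.** *Let $\Sigma_0=\partial E_0$ be compact, where $E_0$ locally minimizes $P(E)-\int_Eh$ and $\Sigma_0$ is stable for this functional. Suppose that (1.1) holds on $\Sigma_0$. Then $E_0$ can be changed in an arbitrarily small neighbourhood of $S=\operatorname{sing}\Sigma_0$ so that its boundary is smooth and has positive conformal Laplacian.*

*Proof.* By doubling a neighbourhood of $\Sigma_0$, we may assume that the ambient manifold is closed. Stability and the Gauss equation give
$$\int_{\Sigma_0}2|\nabla\phi|^2+\operatorname{Sc}_{\Sigma_0}\phi^2\ge c_2\int_{\Sigma_0}\phi^2\qquad\bigl(\phi\in C_c^\infty(\Sigma_0\setminus S)\bigr)\tag{8.1}$$
for some $c_2>0$. Let $S_a$ denote the $a$-neighbourhood of $S$.

*Construction.* The set $E_0$ is $\varepsilon_0$-minimizing below some scale, for every $\varepsilon_0>0$. Fix a small $\varepsilon$, and let $r_*$ be the common scale in Theorem 9. Choose $a'\ll a\ll\varepsilon r_*$. Then choose an everywhere regular $\varepsilon$-minimizing set $E$ very close to $E_0$.

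Its function $\rho$ is positive and satisfies $\rho\le C(\operatorname{dist}(\cdot,S)+a')$. Outside an arbitrarily small neighbourhood of $S$, it is comparable to the corresponding function for $E_0$. Using Lemma 1(2), replace $\rho$ by a comparable smooth function with $|\nabla^k\rho|\le C_k\rho^{1-k}$.

For a radial mollifier $\eta$ and a small $t>0$, put
$$U(x)=\int_{T_xM}\eta(y)\,1_E\bigl(\exp_x(t\rho(x)y)\bigr)\,dy.$$
For a smooth boundary, the level set $\{U=\frac12\}$ is regular and converges smoothly to that boundary as $t\to0$. For fixed $t$, the function $U$ depends continuously in $C^3$ on $E\in L^1_{\rm loc}$, at scale $\rho$. We choose $t$ small first, and then $\varepsilon$.

It follows that $\{U=\frac12\}$ is a smooth hypersurface in $S_{2a}$. In $S_{a'}\setminus S_{a'/2}$ it is a normal graph over $\Sigma_0$ with small scaled $C^2$ norm. Cut off the graph function there. We obtain a closed smooth boundary $\Sigma$, equal to $\Sigma_0$ outside $S_{a'}$.

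For any prescribed $L'$, these choices can be made so that the following holds for each $x\in\Sigma\cap S_a$. After rescaling by $\rho(x)$, the set
$$\Sigma\cap B_{L'\rho(x)}(x)\cap\{\rho\ge\rho(x)/L'\}$$
is as close as we wish in $C^2$ to part of an entire minimizing boundary on which $\varrho\approx\rho$.

*The inequality near $S$.* Take a quadratic partition of unity in $\log\rho$, with intervals of length $L$. Refine each piece by a spatial partition, at $L$ times the largest value of $\rho$ on that piece. This gives functions with
$$\sum\varphi_k^2=1,\qquad\sum|\nabla\varphi_k|^2\le CL^{-2}\rho^{-2}.$$
Each support lies in a set of the above form, with $L'$ depending only on $L$.

Apply Lemma 10 to each $\varphi_k\phi$ and sum. For $L$ large and the approximation close enough,
$$\int_\Sigma\bigl(|\mathrm{II}|^2+c\rho^{-2}\bigr)\phi^2\le3\int_\Sigma|\nabla\phi|^2\qquad(\operatorname{supp}\phi\subset S_a).\tag{8.2}$$
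Put $\mathcal Q(\phi)=\int_\Sigma3|\nabla\phi|^2+\operatorname{Sc}_\Sigma\phi^2$. The Gauss equation gives $\operatorname{Sc}_\Sigma\ge-C(g)-|\mathrm{II}|^2$. So, for small $a$, we have $\mathcal Q(\phi)\ge c_2\int\phi^2$ when $\phi$ is supported in $S_a$. By (8.1), the same holds when $\phi$ is supported outside $S_{a'}$.

*Patching.* Choose $\varphi_1^2+\varphi_2^2=1$, with $\varphi_1$ supported in $S_{a/2}$, with $\varphi_2$ supported outside $S_{a'}$, and with $|\nabla\varphi_i|\le\gamma/\operatorname{dist}(\cdot,S)$. We can make $\gamma\to0$ as $a'\to0$. For every $\phi$,
$$\mathcal Q(\phi)\ge c_2\int\phi^2-C\gamma^2\int_{\Sigma\cap S_{a/2}}\rho^{-2}\phi^2\ge c_2\int\phi^2-C(a)\gamma^2\int\bigl(|\nabla\phi|^2+\phi^2\bigr).$$
The last step is (8.2), applied to $\phi$ times a fixed cutoff. For small $a'$, the operator $-4\Delta+\operatorname{Sc}_\Sigma$ is therefore positive. Since $4(n-1)/(n-2)>4$, so is the conformal Laplacian. ∎

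## 9. Proofs of the main theorems

**Proof of Theorem A.** A positive conformal Laplacian gives a conformal psc metric. For $n\le6$, this follows from (8.1) with $S=\emptyset$.

(1) Minimize mass in the homology class. Locally, the minimizer is a sum of nested minimizing boundaries. By the strict maximum principle [Si], these are locally disjoint or equal. So each component of the support has constant multiplicity and bounds a minimizing set in a neighbourhood. Apply Theorem 11 to each component, and replace multiplicities by parallel copies.

(2) Minimize $P(E)-\int(1_E-1_{E_*})h$ among sets that agree near $\partial M$ with a fixed collar $E_*$ of $\partial_-$. The blow-up of $h$ provides barriers. So there is a minimizer whose frontier is compact in the interior [G2, §5; Zh]. This existence argument is independent of the dimension. Apply Theorem 11.

(3) Choose a smooth proper function $t:M\to\mathbb R$ with $|\nabla t|\le1$ that tends to $-\infty$ and $+\infty$ on the two sides. Let $b\ge0$ be supported in $[-1,1]$, positive at $0$, and so small that $2b(t)<\operatorname{Sc}_g$. The solution of
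$$k'=\tfrac12k^2+b,\qquad k(0)=0,$$
blows up at finite times in both directions. After a small shift of $t$, these times are regular values. Then $h=-k(t)$ satisfies (1.1) on the compact band between them. Apply (2). ∎

Part (3) recovers Zadeh's obstruction from its closed case [GL2]: a psc spin hypersurface cannot map with nonzero degree to an area-enlargeable manifold.

**Proof of Theorem B.** We use the bordism form of the Gromov–Lawson–Schoen–Yau surgery theorem [GL1, SY1; EF, Theorem 1.5]. It concerns two closed $n$-manifolds, $n\ge5$, that are bordant with a given tangential structure. If the structure map of the second is 2-connected and the first admits psc, then so does the second.

Suppose that a psc hypersurface $\Sigma$ is the frontier of a domain in $X\times\mathbb R$ that contains exactly one end. Truncating the domain gives a bordism from $\Sigma$ to $X$. Its tangent bundle is pulled back from $TX\oplus\mathbb R$ by the projection to $X$. For the tangential structure defined by this bundle, the structure map of $X$ is the identity. So $X$ admits psc. It thus suffices to produce such a $\Sigma$.

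Statement (2) follows from the construction in A(3). Statement (1) follows from (2) by passing to the infinite cyclic cover.

For (4), suppose that the width exceeds $2\pi/N$. Choose a smooth function $t$ with $|\nabla t|<1$ that is less than $-\pi/N$ on one boundary component and greater than $\pi/N$ on the other. We may take $\pm\pi/N$ to be regular values. On $\{|t|<\pi/N\}$, the function $h=-n\tan(Nt/2)$ satisfies
$$\operatorname{Sc}_g+\tfrac Nnh^2-2|\nabla h|>nN\bigl(1+\tan^2(Nt/2)-\sec^2(Nt/2)\bigr)=0.$$
So A(2) provides $\Sigma$.

For (3), a complete uniformly psc metric on $X\times\mathbb R^2$ contains arbitrarily wide bands $X\times S^1\times[1,T]$. By (4), $X\times S^1$ admits psc. This contradicts (1). ∎
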